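\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[teo]{Example}

\begin{document}

\title{The Painlev\'e property and Abelian functions\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider rational vector fields, on complex projective manifolds of any dimension, whose solutions are meromorphic functions of time. Their flows are transcendental in general. We prove that such a vector field is integrable by Abelian functions if and only if it preserves a finite measure of Darboux type, and that such a measure always exists when the manifold is not uniruled. We then extend to arbitrary order Poincar\'e's theorem on first order equations of positive genus: an algebraic differential equation with the Painlev\'e property whose phase space is not uniruled is solved by algebraic functions and Abelian functions of Abelian integrals. We also obtain the alternative of Guillot and Rebelo on non-uniruled manifolds of any dimension, for single-valued solutions with countably many singularities.
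\end{abstract}

\section{Introduction}

A rational vector field on a complex projective manifold is called birationally integrable when its flow consists of birational maps. D.~Mar\'{\i}n and M.~Nicolau \cite{MN} have shown that, on a surface, these vector fields become holomorphic on a suitable model, and so do the finite-dimensional Lie algebras that they span. They also observe that birational integrability is strictly stronger than single-valuedness of the solutions. The classical theory of differential equations is concerned with this larger class, and above all with the equations whose solutions are meromorphic. There the flow need not be algebraic in the initial condition.

Two expectations have guided that theory. The first goes back to S.~Kovalevskaya \cite{Kow}: an autonomous system with meromorphic solutions should be integrable by Abelian functions. The Painlev\'e equations show that some further hypothesis is needed. M.~Adler and P.~van Moerbeke \cite{AvM} have studied this implication for systems whose first integrals are already known. The second expectation is that only very special phase spaces can carry new transcendental functions. Its model is a theorem of H.~Poincar\'e \cite{Poi}. If an equation $F(t,y,y')=0$ has no movable singularities other than poles, then it is solved by an elliptic function of an Abelian integral when the curves $F(t,\cdot,\cdot)=0$ have genus one, and by algebraic functions when they have higher genus. Equations of order two were studied from this point of view by \'E.~Picard and P.~Painlev\'e (cf.\ \cite{Pain}).

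Vector fields on surfaces with single-valued solutions are described in the work of A.~Guillot and J.~Rebelo \cite{GR,Gui}. In arbitrary order, A.~Buium \cite{Bui} and H.~Umemura \cite{Ume} have extended Poincar\'e's theorem under the assumption that the equation is regular on a projective model, or that its flow is birational. For phase spaces of general type, transcendental maps are excluded by the extension theorem of S.~Kobayashi and T.~Ochiai \cite{KO}. But already on a K3 surface there are vector fields with meromorphic solutions and transcendental flow.

In this article we remove the assumption on the flow, in every dimension. We find a necessary and sufficient condition for Kovalevskaya's implication to hold, and we prove Poincar\'e's theorem for all phase spaces that are not uniruled.

The proof has three steps. First, we show that the poles of a general solution correspond to exceptional divisors transverse to the vector field. The idea of adding such divisors to the phase space is due to K.~Okamoto \cite{Oka} (see also \cite{ES}). A volume form of finite mass leaves room for only finitely many of them, so there is a model on which the general solution never meets the polar divisor. Second, we let the flow act on functions and pluricanonical forms with integrable singularities. The use of these forms to control transcendental maps comes from F.~Sakai \cite{Sak}. Finally, the minimal model program removes the poles of the vector field along the fibres of the map that these forms define. This last step uses the existence of good minimal models. That result is classical in dimension at most three, and in higher dimension we rely on the recent preprints \cite{OAI,HJL}.

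\section{Statement of the main results}

Let $X$ be a rational vector field on a complex projective manifold $Y$. We denote by $X_\infty$ its reduced polar divisor. The words ``almost every'' refer to the Lebesgue measure class.

\begin{defin}
We say that $X$ \emph{has meromorphic solutions} if the solution through almost every point extends to a holomorphic map $\C\to Y$. We say that $X$ is \emph{integrable by Abelian functions} if the Zariski closure of the orbit of almost every point is birational to an Abelian variety on which $X$ becomes translation invariant.
\end{defin}

For any $X$ there is a dominant rational map such that a very general orbit is Zariski dense in its fibre \cite{Bon}. Hence the Abelian varieties in this definition are the level sets of rational first integrals. The restriction of $X$ to each of them is birationally integrable.

\begin{defin}
A \emph{Darboux measure} on $Y$ is a measure
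\[
\mu=|f_1|^{2a_1}\cdots|f_k|^{2a_k}\,|\Omega|^2,
\]
where $\Omega\neq0$ is a rational form of top degree, $f_i\in\C(Y)^*$ and $a_i\in\R$.
\end{defin}

The local flow of $X$ preserves $\mu$ exactly when $\prod f_i^{a_i}$ is a Jacobi multiplier of $X$ with respect to $\Omega$. Our first result is the following.

\begin{thmm}\label{A}
For a rational vector field $X$ on a projective manifold $Y$ the following conditions are equivalent:
\begin{enumerate}[ (a)]
\item $X$ is integrable by Abelian functions,
\item $X$ has meromorphic solutions and preserves a Darboux measure of finite mass.
\end{enumerate}
If $Y$ is not uniruled, every rational vector field with meromorphic solutions satisfies these conditions.
\end{thmm}

No first integral, homogeneity or bound on the growth of the solutions is assumed in (b). On non-uniruled manifolds the proof gives an algebraic criterion for the meromorphy of the solutions, valid on any smooth model. It also gives a counterpart of the theorem of \cite{MN} on Lie algebras.

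\begin{cor}\label{criterion}
Let $Y$ be a projective manifold that is not uniruled.
\begin{enumerate}[ (1)]
\item A rational vector field $X$ has meromorphic solutions if and only if, for every $m\geq1$, the quotient of any two non-zero sections of $m(K_Y+X_\infty)$ is a first integral of $X$.
\item A finite-dimensional Lie algebra spanned by rational vector fields with meromorphic solutions is Abelian. On a suitable normal projective model, all its elements are tangent to one fibration and regular on its general fibre.
\end{enumerate}
\end{cor}

We turn to non-autonomous equations.

\begin{defin}\label{equation}
An \emph{algebraic differential equation of order $n$} consists of:
\begin{enumerate}[ (i)]
\item a smooth affine curve $C$ with a nowhere vanishing regular $1$-form, written $dt$,
\item a smooth projective morphism $p\colon\Y\to C$ with connected fibres $Y_t$ of dimension $n$,
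\item a rational vector field $X$ on $\Y$ such that $dt(X)=1$ and $X_\infty$ contains no fibre.
\end{enumerate}
It has the \emph{Painlev\'e property} if there is a disc $\D\subset C$ such that the solution through almost every point of $p^{-1}(\D)$ extends to a holomorphic section of $p$ over $\D$.
\end{defin}

This is weaker than the usual condition, which asks for continuation along all paths avoiding a finite set. It is preserved by birational changes of $\Y$, after shrinking $C$ and $\D$.

\begin{thmm}\label{B}
Consider an algebraic differential equation of any order with the Painlev\'e property, and assume that the fibres $Y_t$ are not uniruled. Let $Z$ be the Zariski closure of the solution through a point of $\Y$. For almost every point there are
\begin{enumerate}[ (i)]
\item a finite ramified covering $C'\to C$ and an Abelian variety $A$, possibly of dimension zero,
\item a rational map $g\colon C'\dashrightarrow\operatorname{Lie}(A)$,
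\item a dominant generically finite map $A\times C'\dashrightarrow Z$ over $C$ that sends $\partial_t+g(t)$ to $X$.
\end{enumerate}
\end{thmm}

Thus the general solution is expressed rationally through algebraic functions of $t$ and Abelian functions of $\int g\,dt$. For $n=1$ this is Poincar\'e's theorem. In any order, an equation with the Painlev\'e property whose general solution is a new transcendent must have a uniruled phase space.

Finally, we allow essential singularities. We say that a vector field on $Y$ is \emph{single-valued with countably many singularities} if the solution through almost every point extends to a holomorphic map $\C\setminus K\to Y$, where $K$ is a closed countable set depending on the point.

\begin{thmm}\label{Cthm}
Let $X\neq0$ be a rational vector field on a projective manifold $Y$ which is single-valued with countably many singularities.
\begin{enumerate}[ (1)]
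\item If $Y$ is not uniruled, then $K_Y+X_\infty$ is not big. Moreover, either $X$ is birationally integrable, or it preserves a fibration $Y\dashrightarrow S$ with $0<\dim S<\dim Y$.
\item If $X$ preserves a Darboux measure of finite mass, then almost every solution is obtained from the constants in finitely many steps. Each step is an algebraic operation, or the substitution into Abelian functions of primitives of functions already obtained.
\end{enumerate}
\end{thmm}

Assertion (1) is the analogue of the main theorem of \cite{GR}. Two cases are not covered by our results: solutions with uncountable singular sets, such as natural boundaries, and uniruled manifolds without an invariant Darboux measure of finite mass.

\section{Vector fields on minimal models}

This section contains the algebraic part of the argument. We use the terminology of \cite{KM}. The following is the case of the good minimal model theorem that we need.

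\begin{teo}[\cite{OAI,HJL}]\label{GMM}
Let $(Y,B)$ be a klt pair with rational boundary, projective over a quasi-projective variety $C$. Assume that $K_Y+B$ is pseudo-effective over $C$. Then there is a birational map $Y\dashrightarrow Y'$ over $C$, whose inverse contracts no divisor, such that the transformed pair $(Y',B')$ is klt and $K_{Y'}+B'$ is semiample over $C$. Sufficiently divisible multiples of $K_Y+B$ and $K_{Y'}+B'$ have the same sections.
\end{teo}

A projective manifold is not uniruled if and only if its canonical divisor is pseudo-effective \cite{BDPP}. By Theorem~\ref{GMM}, it then carries a non-zero holomorphic pluricanonical form.

A rational $m$-canonical form $\eta\neq0$ defines the Darboux measure $|\eta|^{2/m}$. We call $\eta$ \emph{integrable} if this measure has finite mass. For a Darboux measure $\mu$ and a prime divisor $E$ on a smooth model of $Y$, we set
\[
\ord_E\mu=\ord_E\Omega+\sum a_i\ord_Ef_i,
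\]
and we denote by $\dv\mu$ the resulting divisor on $Y$. The measure is locally finite if and only if $\ord_E\mu>-1$ for every $E$.

\begin{lema}\label{terminal}
Let $\mu$ be a locally finite Darboux measure on a smooth variety. After a projective modification, the negative part of $\dv\mu$ has smooth support. On such a model, $\ord_E\mu>0$ for every exceptional divisor $E$ over it.
\end{lema}

\begin{proof}
The first assertion is \cite[Proposition 2.36]{KM}. The number $\ord_E\mu$ is at least the discrepancy of $E$ with respect to the negative part. This discrepancy is positive by \cite[Corollary 2.31]{KM}.
\end{proof}

In the next two statements $C$ is a point or a smooth affine curve, and $Y\to C$ is smooth and projective with connected fibres.

\begin{prop}\label{model}
Let $X$ be a rational vector field on $Y$ and let $(Y,B)$ be a klt pair. Assume that $K_Y+B\sim_\Q G$, where $G$ is effective and its support contains $X_\infty$ and the support of $B$. Let $f\colon Y'\to S$ be the fibration defined by $K_{Y'}+B'$. Then, over a dense open subset $S^\circ\subset S$:
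\begin{enumerate}[ (a)]
\item $X$ is regular and projects onto a vector field $X_S$,
\item each fibre $F$ is klt with $K_F\sim_\Q0$, and $\Aut_0(F)$ is an Abelian variety.
\end{enumerate}
\end{prop}

\begin{proof}
The transform $G'$ of $G$ is effective and $\Q$-linearly trivial on a general fibre, so it does not meet that fibre. Hence $B'$ does not meet it either, and $K_F\sim_\Q0$.

Every prime divisor of $Y'$ is a divisor of $Y$. Therefore $X$ has no poles in codimension one outside $G'$, and it is regular there because $Y'$ is normal. It acts on $f_*\OO_{Y'}=\OO_S$ over $S^\circ$, which proves (a).

The last assertion is well known, and we recall the reason. A generator of $H^0(F,mK_F)$ defines a finite measure on $F$. Every automorphism multiplies this measure by a constant, and so preserves it. If $\mathbb G_a$ or $\mathbb G_m$ acted non-trivially, the iterates of a suitable element would take a general point towards a fixed point, contrary to Poincar\'e recurrence. We conclude by Chevalley's theorem.
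\end{proof}

\begin{lema}\label{isotrivial}
Assume moreover that $X$ has a Zariski dense orbit. After shrinking $S^\circ$, the following holds.
\begin{enumerate}[ (a)]
\item There is a finite Galois covering $S'\to S^\circ$ with $Y'\times_SS'\cong F\times S'$. On this product $X=X_S+g$, where $g\colon S'\to\operatorname{Lie}\Aut_0(F)$ is regular.
\item For sufficiently divisible $m$ there is a relative $m$-canonical form $\theta$ of $f$ over $S^\circ$ which has mass one on each fibre and is preserved by $X$.
\end{enumerate}
\end{lema}

\begin{proof}
The flow of $X$ identifies the fibres over a local orbit of $X_S$ with a fixed one $F$. These isomorphisms preserve the cohomology class of a relatively ample line bundle. The isomorphisms with this property form a scheme of finite type over $S^\circ$. Its image contains a Zariski dense orbit, so it has a multisection. This gives the product structure, and $X-X_S$ is a regular vertical vector field on it.

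Choose a generator of some $H^0(F,m_0K_F)$ of mass one, and regard it as a relative form on $F\times S'$. A deck transformation multiplies it by a holomorphic function of modulus one on $S'$, that is, by a constant. We obtain a character of a finite group, so a power $\theta$ of the form descends. The flow also multiplies $\theta$ by a holomorphic function of modulus one, which equals $1$ at time zero.
\end{proof}

\section{The poles of a general solution}

We begin with three examples that show the role of the hypotheses.

\begin{ex}
On an elliptic K3 surface $y^2=x^3+a(s)x+b(s)$, the vector field $2y\partial_x+(3x^2+a(s))\partial_y$ has meromorphic solutions. It is not birationally integrable, because the birational group of the surface is discrete.
\end{ex}

\begin{ex}
The first Painlev\'e equation gives the vector field $\partial_t+z\partial_y+(6y^2+t)\partial_z$ on $\PP^3$. It has meromorphic solutions and preserves the Lebesgue measure of $\C^3$, whose mass is infinite. Its solutions are new transcendents. Thus neither the finiteness of the mass in Theorem~\ref{A} nor the hypothesis on the fibres in Theorem~\ref{B} can be omitted.
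\end{ex}

\begin{ex}
On the square of an elliptic curve, $\partial_u+\wp(u)\partial_v$ preserves the Haar measure. Its solutions $(t+a,\,b-\zeta(t+a))$ are single-valued, with essential singularities at the poles of $\zeta$. Hence the conclusion of Theorem~\ref{A} fails under the hypothesis of Theorem~\ref{Cthm}.
\end{ex}

Let us fix an equation as in Definition~\ref{equation}. A vector field $X$ on $Y$ is included as the equation $\partial_t+X$ on $Y\times\C$, and in that case we take $\D=\C$.

\begin{defin}
A \emph{pole divisor} is a prime divisor on a modification of $\Y$, exceptional over $\Y$, such that $X$ is regular and transverse to it at its generic point.
\end{defin}

\begin{lema}\label{local}
Let $\Phi(t,x)$ be a holomorphic family of pairwise distinct local solutions, depending on $n$ parameters $x$, whose Jacobian does not vanish identically. Let $H$ be a connected smooth hypersurface in its domain, transverse to $\partial_t$, with $\Phi(H)\subset X_\infty$. Then there is a modification of $\Y$ on which the lift of $\Phi$ is locally biholomorphic at a general point of $H$ and sends $H$ into a pole divisor.
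\end{lema}

\begin{proof}
Suppose that $\Phi(H)$ lies in an algebraic subset of codimension at least two. Take a smooth modification on which the preimage of this subset is a divisor. The Jacobian of the modification vanishes on that divisor. The lift of $\Phi$ is holomorphic at a general point of $H$, and its Jacobian vanishes along $H$ to a smaller order than that of $\Phi$.

After finitely many steps, $\Phi(H)$ lies in no such subset. In particular, a general point $y\in\Phi(H)$ is a regular point of the foliation defined by $X$. Let $b=(b_1,\dots,b_n)$ be a local submersion defining the foliation. The leaf through $y$ is a section of $p$, so $(t,b)$ are coordinates at $y$.

In these coordinates $\Phi(t,x)=(t,b(x))$. The map $x\mapsto b(x)$ is injective because the solutions are distinct. Hence $\Phi$ is locally biholomorphic and $X=\Phi_*\partial_t$ is regular at $y$. Since $y$ lies over $X_\infty$, the modification is not an isomorphism at $y$. Therefore $\Phi(H)$ is contained in an exceptional divisor, and $X$ is transverse to it.
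\end{proof}

Call a point $x\in p^{-1}(\D)\setminus X_\infty$ \emph{admissible} if its solution extends to a holomorphic section $\varphi_x$ over $\D\setminus K_x$, with $K_x$ closed and countable. We take $K_x$ as small as possible. In the rest of this section we assume that almost every point is admissible. Using flow boxes, we see that almost every point of $Y_s$ is then admissible, for each $s\in\D$.

Fix $s$. For an admissible $x\in Y_s$, let $R_x$ be the set of $t\in\D\setminus K_x$ with $\varphi_x(t)\notin X_\infty$. It is connected, since its complement is closed and countable. Following the flow along a path in $R_x$ gives a germ of biholomorphism
\[
\Phi_t\colon(Y_s,x)\longrightarrow(Y_t,\varphi_x(t)).
\]
It does not depend on the path, because any two determinations agree at the admissible points near $x$.

For a relative $m$-canonical form $\eta$ with poles in $X_\infty$ we put $J_\eta(t,x)=(\Phi_t^*\eta)(x)$. This is holomorphic in $t\in R_x$. The map $\Phi_t$ is injective on the set of admissible $x$ with $t\in R_x$. Integrating over this set, we obtain
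\begin{equation}\label{mass}
\int|J_\eta(t,\cdot)|^{2/m}\leq\int_{Y_t}|\eta|^{2/m}.
\end{equation}

\begin{prop}\label{poles}
For almost every $x\in Y_s$ the following holds. If $t_0\notin K_x$ and $\varphi_x(t_0)\in X_\infty$, then near $(t_0,x)$ the flow lifts to a local biholomorphism into a modification of $\Y$, which sends $(t_0,x)$ to a point of a pole divisor.
\end{prop}

\begin{proof}
Choose a countable basis of discs in $\D$. Each $t_0$ as above lies in one of them, say $\D_0$, such that $\overline{\D}_0\cap K_x=\emptyset$ and $\partial\D_0\subset R_x$. Fix $\D_0$ and let $P$ be the set of admissible points with these two properties. After discarding a null set, we can assume that $P$ is not null in any neighborhood of $x$.

The flow is holomorphic near $\partial\D_0\times N$, where $N$ is a small ball around $x$. For the parameters in $P\cap N$ it extends to $\D_0$. By E.~E.~Levi's theorem \cite{Siu}, a meromorphic function near $\partial\D_0\times N$ that extends meromorphically to $\D_0$ for a non-null set of parameters extends meromorphically to $\D_0\times N$. Hence the flow extends to a meromorphic map $\Phi\colon\D_0\times N\dashrightarrow\Y$.

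The hypersurface $\Phi^{-1}(X_\infty)$ is finite over $N$, so it is generically transverse to $\partial_t$. We apply Lemma~\ref{local} to each of its components. The points where the conclusion fails, including the indeterminacy points, lie in analytic sets of codimension at least two. These project onto a null subset of $N$. Countably many pairs $(\D_0,N)$ suffice.
\end{proof}

In particular, if $\eta$ is holomorphic on $\Y$, then for almost every $x$ the function $J_\eta(\cdot,x)$ is holomorphic on $\D\setminus K_x$ and vanishes whenever $\varphi_x$ meets $X_\infty$.

\begin{cor}\label{avoid}
Let $X$ be a vector field on a projective manifold $Y$ which is single-valued with countably many singularities and preserves a Darboux measure $\mu$ of finite mass. Assume that $Y$ is a model as in Lemma~\ref{terminal}. Let $D$ be the union of $X_\infty$ and the support of $\dv\mu$. Then $\varphi_x(\C\setminus K_x)\subset Y\setminus D$ for almost every $x$.
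\end{cor}

\begin{proof}
The measure $\mu\otimes|dt|^2$ on $Y\times\C$ is invariant. It therefore has order zero along any divisor to which the vector field is regular and transverse. By Lemma~\ref{terminal} there is no pole divisor, and by Proposition~\ref{poles} almost every solution avoids $X_\infty$. Outside $X_\infty$ the support of $\dv\mu$ is invariant, so it is avoided too.
\end{proof}

\section{Vector fields with meromorphic solutions}

In this section we prove Theorem~\ref{A} and Corollary~\ref{criterion}. The first integrals are produced by the following remark.

\begin{lema}\label{liouville}
Let $h(t,x)$ be measurable, and entire in $t$ for almost every $x$. Suppose that, for some $\varepsilon>0$ and every $t$,
\[
\int|h(t,x)|^\varepsilon\,d\mu(x)\leq\int|h(0,x)|^\varepsilon\,d\mu(x)<\infty.
\]
Then $h(\cdot,x)$ is constant for almost every $x$.
\end{lema}

\begin{proof}
The mean of $|h(\cdot,x)|^\varepsilon$ on the unit circle is at least its value at $0$. The inequality is strict unless $h(\cdot,x)$ is constant. It remains to integrate with respect to $x$.
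\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Assume (b), and choose $Y$ and $D$ as in Corollary~\ref{avoid}. Let $h$ be a regular function on $Y\setminus D$. For almost every $x$ the function $h\circ\varphi_x$ is entire. For small $\varepsilon>0$ the function $|h|^\varepsilon$ is $\mu$-integrable, as one sees on a log resolution. Since $\Phi_t$ is injective and preserves $\mu$, Lemma~\ref{liouville} applies to $h(\varphi_x(t))$. We conclude that
\begin{equation}\label{integrals}
X(h)=0\qquad\text{for every }h\in\OO(Y\setminus D).
\end{equation}

We now move the exponents $a_i$ to nearby rational values without changing the support of $\dv\mu$. This is possible because the vanishing of a coefficient is an affine condition on the $a_i$ defined over $\Q$. We obtain effective $\Q$-divisors $P$ and $N$, supported on $D$, such that $K_Y\sim_\Q P-N$ and $(Y,N)$ is klt. For a small rational $\delta>0$ we set
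\begin{equation}\label{BG}
B=N+\delta D,\qquad G=P+\delta D.
\end{equation}
Then $(Y,B)$ is klt and $K_Y+B\sim_\Q G$, so Proposition~\ref{model} provides a fibration $f\colon Y'\to S$.

The field $\C(S)$ is generated by sections of multiples of $G$, which are regular functions on $Y\setminus D$. By \eqref{integrals}, $X$ is tangent to the fibres of $f$. On a general fibre $F$ it generates a one-parameter subgroup of the Abelian variety $\Aut_0(F)$. The Zariski closure of each orbit is then a quotient of an Abelian subvariety, and (a) follows.

Conversely, assume (a). The solutions are clearly meromorphic. After a modification, the orbit closures are the fibres of a morphism $f\colon Y\to S$, with $S$ smooth and projective. The generic fibre has a non-zero holomorphic form of top degree, which is preserved by $X$. Multiplying it by a rational form of top degree on $S$, we obtain an invariant form $\Omega$ on $Y$ with only vertical poles. If $S$ is a point, we take $\mu=|\Omega|^2$.

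Otherwise choose an effective very ample divisor $H$ on $S$ with $\dv\Omega+f^*H\geq0$. Let $H'\in|2H|$ be general and let $h\in\C(S)$ have divisor $2H-H'$. The Darboux measure $\mu=|h\circ f|\,|\Omega|^2$ is invariant, and $\dv\mu\geq-\frac12f^*H'$. It has finite mass because $f^*H'$ is smooth, by Bertini's theorem.

Finally, suppose that $Y$ is not uniruled and that $X$ has meromorphic solutions. Let $\eta\neq0$ be a holomorphic $m$-canonical form. By Proposition~\ref{poles}, the function $J_\eta(t,x)/\eta(x)$ is entire in $t$ for almost every $x$. By \eqref{mass} and Lemma~\ref{liouville} it is constant. Hence $X$ preserves $|\eta|^{2/m}$, which has finite mass.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{criterion}]
Let $\eta$ be as above and let $\mu=|\eta|^{2/m}$. Since $\dv\mu\geq0$, Corollary~\ref{avoid} requires no modification of $Y$.

(1) If $X$ has meromorphic solutions, \eqref{integrals} shows that $\sigma/\eta^k$ is a first integral for every section $\sigma$ of $km(K_Y+X_\infty)$. Taking $m$-th powers of sections, we get the stated condition. Conversely, apply Proposition~\ref{model} with $B=\delta X_\infty$ and $G=\dv\mu+B$. The condition says that $X_S=0$. So $X$ is tangent to the general fibre and regular on it, and its solutions are meromorphic.

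(2) Let $\mathfrak g$ be the Lie algebra, and let $D$ be the union of the zero divisor of $\eta$ and the polar divisors of its elements. Let $X\in\mathfrak g$ have meromorphic solutions. Almost every solution avoids $X_\infty$ and the zeros of $\eta$. Along it we have
\[
\Phi_t^*X'=e^{t\operatorname{ad}X}X'\in\mathfrak g\qquad\text{for every }X'\in\mathfrak g,
\]
so it avoids the poles of $X'$ as well. The proof of \eqref{integrals} now shows that the regular functions on $Y\setminus D$ are first integrals of $X$, and hence of all of $\mathfrak g$.

Apply Proposition~\ref{model} with $B=\delta D$. The elements of $\mathfrak g$ are tangent to the general fibre $F$ and restrict to the Abelian Lie algebra of $\Aut_0(F)$. Therefore their brackets vanish.
\end{proof}

\section{Non-autonomous equations}

For a non-autonomous equation the right-hand side of \eqref{mass} depends on $t$, and Lemma~\ref{liouville} is not available. We replace it by the next lemma. The Lie derivative $L_X$ acts on relative pluricanonical forms because $dt(X)=1$.

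\begin{lema}\label{derivative}
Assume the Painlev\'e property on $\D$. Let $\eta$ be a relative $m$-canonical form with poles in $X_\infty$, whose mass on $Y_t$ is locally bounded for $t\in\D$. Suppose that $\eta$ has no pole along any pole divisor dominating $C$. Then $L_X^k\eta$ is integrable on $Y_s$ for all $k\geq0$ and $s\in\D$.
\end{lema}

\begin{proof}
By Proposition~\ref{poles}, for almost every $x$ the function $J_\eta(\cdot,x)$ is meromorphic on $\D$, and its poles come from poles of $\eta$ along pole divisors. Those dominating $C$ give none, by hypothesis. One lying over a point $t_0$ would give a pole at $t_0$ for an open set of $x$. Then the left-hand side of \eqref{mass} would be unbounded as $t\to t_0$. Hence $J_\eta(\cdot,x)$ is holomorphic for almost every $x$.

Let $\D_0$ be a small disc centered at $s$. Cauchy's estimates and the mean value inequality give a constant $c_k$ such that
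\[
|L_X^k\eta(x)|^{2/m}=|\partial_t^kJ_\eta(s,x)|^{2/m}\leq c_k\int_{\D_0}|J_\eta(t,x)|^{2/m}\,|dt|^2.
\]
We integrate over $x\in Y_s$ and use \eqref{mass}.
\end{proof}

\begin{prop}\label{finite}
An equation with the Painlev\'e property and non-uniruled fibres has only finitely many pole divisors dominating $C$.
\end{prop}

\begin{proof}
Let $\eta\neq0$ be a relative $m$-canonical form that is regular on $\Y$. By Lemma~\ref{derivative}, the forms $L_X^k\eta$ are integrable on the fibres over $\D$. So their poles, which lie in $X_\infty$, have order less than $m$. Hence they span a finite-dimensional vector space over $\C(C)$, generated say by those with $k\leq k_0$.

Let $E$ be a pole divisor dominating $C$. All these forms are regular along $E$. Since $X$ is transverse to $E$, the operator $L_X$ lowers a positive order of vanishing by exactly one. Therefore $\ord_EL_X^k\eta=0$ for some $k$, and hence for some $k\leq k_0$.

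Suppose that there are infinitely many such divisors $E_1,E_2,\dots$. A very general $\C$-linear combination $\eta'$ of the generators has order zero along all of them. It is integrable on the fibres over $\D$, so the measure $|\eta'|^{2/m}|dt|^2$ is locally finite after shrinking $C$. By Lemma~\ref{terminal}, only finitely many exceptional divisors can have order zero for this measure. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The very general orbit closures $Z$ are the fibres of a rational map \cite{Bon}. By Fubini's theorem, almost every one of them inherits the Painlev\'e property. Their general fibres over $C$ are not uniruled, since they move in families that cover the $Y_t$. We replace $\Y$ by a smooth model of $Z$, and $C$ by an open subset of the Stein factorization. Thus we can assume that $X$ has a Zariski dense orbit. We shrink $C$ and $\D$ when necessary.

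\medskip
{\bf 1.} By Proposition~\ref{finite}, after a modification there is no pole divisor dominating $C$. We can also assume that $D=X_\infty$ has simple normal crossings relative to $C$. Consider the vector bundle
\[
V=p_*\OO_\Y\big(mK_{\Y/C}+(m-1)D\big).
\]
Its fibre $V_t$ consists exactly of the integrable $m$-canonical forms on $Y_t$ with poles in $D$. By Lemma~\ref{derivative}, $L_X$ preserves $V$.

\medskip
{\bf 2.} We apply Proposition~\ref{model} with $B=D/2$, which is allowed because $K_\Y$ is $\Q$-linearly equivalent to an effective divisor. We obtain a fibration $f\colon\Y'\to S$ over $C$, and Lemma~\ref{isotrivial} gives the form $\theta$. We take $m$ sufficiently divisible.

A section $\eta$ of $V$ is regular on the general fibre of $f$. It can therefore be written $\eta=\theta\otimes f^*w$, where $w$ is a rational relative $m$-canonical form on $S\to C$. This identifies $V$ with a bundle $W$ of such forms, which has three properties:
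\begin{enumerate}[ (i)]
\item The elements of $W_t$ are integrable on $S_t$, since $\theta$ has mass one on each fibre.
\item $W_t$ maps $S_t$ birationally onto its image in $\PP(W_t^*)$, since $V_t$ contains the sections of $m(K_{Y_t}+D_t/2)$.
\item $L_{X_S}$ preserves $W$, since $X$ preserves $\theta$.
\end{enumerate}
By (iii), $L_{X_S}$ is a linear connection on $W$. By (ii), the local flow $\Psi_{s,t}$ of $X_S$ from $S_s$ to $S_t$ is the restriction of a projective linear map. It satisfies $\Psi_{s,t}^*W_t=W_s$.

\medskip
{\bf 3.} Fix a general $s$. Let $I$ be the set of pairs $(t,\gamma)$, where $\gamma\colon\PP(W_s^*)\to\PP(W_t^*)$ is a projective isomorphism inducing a birational map $S_s\dashrightarrow S_t$ with $\gamma^*W_t=W_s$. This set is constructible. Its non-empty fibres over $C$ are torsors under its fibre $\Gamma$ at $s$.

The group $\Gamma$ is linear algebraic and acts faithfully on $W_s$ by pull-back. It preserves the function $w\mapsto\int_{S_s}|w|^{2/m}$, which is finite by (i). So $\Gamma$ is a bounded algebraic subgroup of $\operatorname{GL}(W_s)$, and hence it is finite. This is the classical argument for varieties of general type.

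It follows that $\dim I\leq1$. Since $(t,\Psi_{s,t})\in I$, the general orbits of $X_S$ are contained in algebraic curves. But a very general orbit is Zariski dense in $S$. Therefore $\dim S=1$, that is, $S=C$.

\medskip
{\bf 4.} By Lemma~\ref{isotrivial}, after a finite covering $C'\to C$ the equation becomes $\partial_t+g(t)$ on $F\times C'$, with $g(t)$ in the Lie algebra of the Abelian variety $\Aut_0(F)$. Each solution stays in one orbit of this group. These orbits are closed and some solution is Zariski dense, so $F$ is a single orbit. Hence $F$ is an Abelian variety, and the theorem is proved.
\end{proof}

\section{Solutions with essential singularities}

In this last section we prove Theorem~\ref{Cthm}. We use two elementary facts. A non-empty closed countable subset of $\C$ has an isolated point. And if $h$ is holomorphic on a punctured disc and $|h|^\varepsilon$ is integrable for some $\varepsilon>0$, then $h$ is meromorphic at the puncture, by the mean value inequality.

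\begin{proof}[Proof of Theorem~\ref{Cthm}]
(1) Suppose that $K_Y+X_\infty$ is big, and choose a rational $\delta\in(0,1)$ such that $(Y,\delta X_\infty)$ is klt. Since $K_Y$ is $\Q$-linearly equivalent to an effective divisor, $K_Y+\delta X_\infty$ is big as well. For a suitable $m$ there are therefore integrable $m$-canonical forms $\eta_0,\dots,\eta_r$, with poles in $X_\infty$, whose quotients generate $\C(Y)$. We can take $\eta_0$ holomorphic. By \eqref{mass} and Fubini's theorem, the functions $|J_{\eta_i}(\cdot,x)|^{2/m}$ are locally integrable on $\C$ for almost every $x$.

Let $t_0$ be an isolated point of $K_x$. The function $J_{\eta_0}(\cdot,x)$ is holomorphic on a punctured neighborhood of $t_0$, hence meromorphic at $t_0$, and its zeros do not accumulate there. By Proposition~\ref{poles}, it vanishes whenever $\varphi_x$ meets $X_\infty$. So $\varphi_x$ avoids $X_\infty$ on a smaller punctured neighborhood.

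Consequently all the $J_{\eta_i}(\cdot,x)$ are meromorphic at $t_0$, and so are the functions
\[
(\eta_i/\eta_0)\circ\varphi_x=J_{\eta_i}/J_{\eta_0}.
\]
Thus $\varphi_x$ extends to $t_0$, contrary to the minimality of $K_x$. We deduce that $K_x$ is empty for almost every $x$. Corollary~\ref{criterion} then gives $X=0$, a contradiction.

Now apply Proposition~\ref{model} with $B=\delta X_\infty$. We have just shown that $\dim S<\dim Y$. If $\dim S>0$, then $f$ is the required invariant fibration. If $S$ is a point, $X$ is regular on the projective variety $Y'$, and so it is birationally integrable.

\medskip
(2) We argue by induction on $\dim Y$. The measure $\mu$ induces an invariant Darboux measure of finite mass on almost every orbit closure. So we can assume that $X$ has a Zariski dense orbit and that $\dim Y>0$. Choose $Y$ and $D$ as in Corollary~\ref{avoid}, define $B$ and $G$ by \eqref{BG}, and let $f\colon Y'\to S$ be the associated fibration.

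Suppose that $\dim S=\dim Y$. Then the regular functions $h$ on $Y\setminus D$ generate $\C(Y)$. For almost every $x$, the function $h\circ\varphi_x$ is holomorphic on $\C\setminus K_x$. A small power of its modulus is locally integrable on $\C$, by the invariance of $\mu$. As before, $K_x$ has no isolated point and is therefore empty. Then \eqref{integrals} gives $X=0$, which is impossible. Hence $\dim S<\dim Y$.

Let $\theta$ be the form of Lemma~\ref{isotrivial} and let $\omega$ be a rational form of top degree on $S$. We can write
\[
\mu=|\theta|^{2/m}\,|f^*\omega|^2\prod_j|h_j|^{2c_j},
\]
with $h_j\in\C(Y)^*$ and with real numbers $c_j$ that are linearly independent over $\Q$. The divisor of $\mu$ does not meet the general fibre of $f$. By the independence of the $c_j$, neither does the divisor of any $h_j$, so $h_j\in\C(S)$. It follows that $f_*\mu$ is a Darboux measure of finite mass, preserved by $X_S$.

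The solutions $f\circ\varphi_x$ of $X_S$ are single-valued with countably many singularities. So the induction hypothesis applies to $X_S$ on a smooth model of $S$. By Lemma~\ref{isotrivial}, a solution of $X$ is obtained by lifting a solution of $X_S$ to a curve $\sigma(t)$ in $S'$, which is an algebraic operation, and then forming
\[
\exp\Big(\int g(\sigma(t))\,dt\Big)\cdot y,\qquad y\in F,
\]
where $\exp$ is the exponential map of the Abelian variety $\Aut_0(F)$. This completes the induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AvM} M.~Adler and P.~van Moerbeke. The complex geometry of the Kowalewski--Painlev\'e analysis. \emph{Invent. Math.} 97 (1989), 3--51.

\bibitem{Bon} P.~Bonnet. Minimal invariant varieties and first integrals for algebraic foliations. \emph{Bull. Braz. Math. Soc.} 37 (2006), 1--17.

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell. The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. \emph{J. Algebraic Geom.} 22 (2013), 201--248.

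\bibitem{Bui} A.~Buium. \emph{Differential function fields and moduli of algebraic varieties}. Lecture Notes in Math. 1226, Springer, 1986.

\bibitem{ES} N.~Ercolani and E.~D.~Siggia. Painlev\'e property and geometry. \emph{Physica D} 34 (1989), 303--346.

\bibitem{Gui} A.~Guillot. Meromorphic vector fields with single-valued solutions on complex surfaces. \emph{Adv. Math.} 354 (2019). arXiv:1603.02288.

\bibitem{GR} A.~Guillot and J.~Rebelo. Semicomplete meromorphic vector fields on complex surfaces. \emph{J. Reine Angew. Math.} 667 (2012), 27--65.

\bibitem{HJL} Z.~Hu, Y.~Ji and K.~Liu. Log abundance via pluricanonical nonvanishing. Preprint, arXiv:2612.25116, 2026.

\bibitem{KO} S.~Kobayashi and T.~Ochiai. Meromorphic mappings onto compact complex spaces of general type. \emph{Invent. Math.} 31 (1975), 7--16.

\bibitem{KM} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

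\bibitem{Kow} S.~Kowalevski. Sur le probl\`eme de la rotation d'un corps solide autour d'un point fixe. \emph{Acta Math.} 12 (1889), 177--232.

\bibitem{MN} D.~Mar\'{\i}n and M.~Nicolau. Birationally integrable vector fields on complex projective surfaces. arXiv preprint, September 2025.

\bibitem{Oka} K.~Okamoto. Sur les feuilletages associ\'es aux \'equations du second ordre \`a points critiques fixes de P.~Painlev\'e. \emph{Japan. J. Math.} 5 (1979), 1--79.

\bibitem{OAI} OpenAI. Log abundance in characteristic zero. Preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{Pain} P.~Painlev\'e. \emph{Le\c{c}ons sur la th\'eorie analytique des \'equations diff\'erentielles, profess\'ees \`a Stockholm}. Hermann, 1897.

\bibitem{Poi} H.~Poincar\'e. Sur un th\'eor\`eme de M.~Fuchs. \emph{Acta Math.} 7 (1885), 1--32.

\bibitem{Sak} F.~Sakai. Kodaira dimensions of complements of divisors. In \emph{Complex analysis and algebraic geometry}, Iwanami Shoten, 1977, 239--257.

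\bibitem{Siu} Y.-T.~Siu. \emph{Techniques of extension of analytic objects}. Marcel Dekker, 1974.

\bibitem{Ume} H.~Umemura. Birational automorphism groups and differential equations. \emph{Nagoya Math. J.} 119 (1990), 1--80.

\end{thebibliography}

\end{document}
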